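\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\newtheorem{conj}{Conjecture}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\title{On sums of products and products of matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $A$ be a finite set of complex numbers. We prove that the set $kA^{(k)}$ of sums of $k$ products of $k$ elements of $A$ satisfies
$$|kA^{(k)}|\geq \left(|A|/k^{C}\right)^{ck},$$
with absolute constants $c,C>0$. The exponent has the optimal order of magnitude in $k$.

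The same method applies to linear groups. If a finite set $A\subset GL_d(\C)$ generates a group with no nontrivial virtually solvable normal subgroup, then
$$|A^k|\geq |A|^{ck}\qquad\mbox{for all } k\geq 1,$$
where $c>0$ depends only on $d$. In fact, a bounded power of $A\cup\{1\}$ expands every finite set of matrices by a factor of at least $|A|$. This gives the product theorem in characteristic zero with the optimal order of growth in the exponent.
\end{abstract}

\maketitle

\section{Introduction}
Let $A\subset\C$ be finite. We write $A^{(l)}$ for the set of products of $l$ elements of $A$, and $kB$ for the set of sums of $k$ elements of a set $B$. The question we address is how small the set
$$kA^{(l)}=A^{(l)}+\dots+A^{(l)}$$
can be. It is the set of values of the diagonal $l$-linear form on the grid $A\times\dots\times A\subset\C^k$.

The case $k=l=2$ is the Cartesian product case of the problem on values of bilinear forms studied by Iosevich, Roche-Newton and Rudnev \cite{IRR}. They proved $|AA+AA|\gg|A|^{19/12}$ for real $A$ (see \cite{RS} for an improvement), and the expected exponent is $2$. In general, arithmetic progressions show that the exponent is at most $l$, and geometric progressions show that it is at most $k$. This suggests the following.

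\begin{conj}\label{cj} For all $k\geq 2$ and $\eps>0$ one has $|kA^{(k)}|\gg_{k,\eps}|A|^{k-\eps}$. \end{conj}

Erd\H os and Szemer\'edi \cite{ES} conjectured more, that one of $kA$ and $A^{(k)}$ is already this large. Over the reals this is false by a wide margin. Bloom, Sawin, Schildkraut and Zhelezov \cite{BSSZ} found arbitrarily large sets for which both have size $|A|^{O(\log k/\log\log k)}$. So an exponent linear in $k$ can only come from using the two operations together.

The known bounds of this kind are exponentially wasteful in one of the operations. To reach the exponent $m$, Balog and Roche-Newton \cite{BR} use $m$ factors and $4^{m-1}$ summands. Recent work of Garaev and Konyagin \cite{GK} needs only $O(m^3\log m)$ summands, but $\exp(O(m^2\log^2m))$ factors. For $kA^{(k)}$ these results give an exponent of order $\log k$. We show that $(1+\eps)m$ summands and $O_\eps(m)$ factors suffice, which proves Conjecture \ref{cj} up to a constant factor in the exponent. We do not obtain the constant $1$, and our results give nothing new for $k=2$, or for the conjecture on planar point sets in \cite{IRR}.

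\medskip
The second moment approach to bilinear forms discussed in \cite{IRR} takes place in the group $SL_2$, and there is a parallel growth question for matrices. For a finite set $A$ in a group, let $A^k$ be the set of products of $k$ elements of $A$. Suppose that $A$ generates a Zariski dense subgroup of a simple algebraic group over $\C$. The product theorem of Breuillard, Green and Tao \cite{BGT} and Pyber and Szab\'o \cite{PS}, which followed the work of Helfgott \cite{H} and Chang \cite{Ch}, states that $|A^3|\geq|A|^{1+c}$. Iteration gives $|A^k|\geq|A|^{k^{c'}}$ for large $k$, with a small $c'>0$. Breuillard's uniform Tits alternative \cite{B2} gives growth at an exponential rate, but the rate does not increase with $|A|$.

The trivial upper bound is $|A|^k$. Lower bounds with an exponent linear in $k$ were proved for free groups by Razborov \cite{R} and Safin \cite{S}, and for groups acting suitably on hyperbolic spaces by Delzant and Steenbock \cite{DS}. We prove such a bound for all linear groups in characteristic zero. As far as we know it is new even for $SL_2(\C)$.

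\medskip
Both proofs treat the elements of $A$ as digits. After specialising to a number field, we find a base, made of boundedly many elements of $A$, whose height is much larger than that of any digit. At the places where the base contracts, a word is close to its leading digit. By the product formula, two different digits cannot be close at that many places. So the leading digit can be read off from the word, however large $A$ is.

Several ingredients are borrowed. The link between expansions in an algebraic base and its height is the subject of work of Breuillard and Varj\'u \cite{BV}. Lemma \ref{disc} is a standard discriminant estimate, of the type behind Bilu's equidistribution theorem \cite{Bi}. For matrices we use Breuillard's height gap theorem \cite{B1}, and his idea from \cite{B2} of extracting a proximal element from it. The use of a bounded set of multipliers to move a vector away from a repelling hyperplane goes back to Abels, Margulis and Soifer \cite{AMS}. Closest in spirit is the work of Becker and Breuillard \cite{BB}, who combine heights with a ping-pong argument to obtain spectral gaps that are uniform in $A$. Our point is that the gain can be made polynomial in $|A|$.

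The symbols $\ll$, $\gg$ and $O$ have their usual meaning, and $c,C$ denote positive constants. All finite sets are nonempty, and $\E$ denotes an average.

\section{Main results}

\begin{theorem}\label{sp} For every $\eps\in(0,1)$ there is an integer $M$ such that, for all $k\geq2$ and all finite $A\subset\C$,
\begin{equation}\label{speq}|kA^{(Mk)}|\geq\left(|A|/k^M\right)^{(1-\eps)k}.\end{equation}
In particular, $|kA^{(k)}|\geq(|A|/k^C)^{ck}$ with absolute constants $c,C>0$.
\end{theorem}

The second claim follows from the first with $\eps=1/2$ and $\lfloor k/M\rfloor$ in place of $k$, since it is trivial for bounded $k$. The number of summands in \eqref{speq} is optimal up to the factor $1-\eps$, and the number of factors is optimal up to a constant. Examples are given in the appendix.

\begin{theorem}\label{gr} For every $d$ there is an integer $N$ with the following property. Let $A\subset GL_d(\C)$ be finite. Then the group $\langle A\rangle$ has a virtually solvable normal subgroup $R$ such that, with $m$ the number of cosets of $R$ that meet $A$,
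\begin{equation}\label{greq}|A^k|\geq m^{k/N}\qquad\mbox{for all }k\geq1.\end{equation}
If $1\in A$, then moreover
\begin{equation}\label{exp}|A^NU|\geq m|U|\qquad\mbox{for every finite }U\subset GL_d(\C).\end{equation}
\end{theorem}

Note that \eqref{exp} assumes no relation between $|A|$ and $|U|$. If $\langle A\rangle$ is Zariski dense in a connected semisimple group, then $R$ is central, and \eqref{greq} becomes $|A^k|\geq|A|^{ck}$. Together with Ruzsa's inequalities this recovers the product theorem over $\C$, which we do not use.

For bilinear forms we get the following consequence.

\begin{corollary} Let $\omega$ be a non-degenerate bilinear form on $\C^2$, and let $q,q'\neq0$. Suppose that a finite set $A\subset SL_2(\C)$ contains $1$ and generates a group which is not virtually solvable. Then $\omega(gq,q')$ takes at least $|A|^{ck}$ values for $g\in A^{k+2}$, where $c>0$ is absolute.
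\end{corollary}

\begin{proof} The group $\langle A\rangle$ is Zariski dense, so $|A^k|\geq|A|^{4ck}$ for some absolute $c$. It fixes no line, so there are $a,b\in A$ such that $q,aq$ are linearly independent, and so are the functionals $\omega(\cdot,q')$, $\omega(b\,\cdot,q')$. An element $g\in A^k$ is determined by the four values $\omega(b^iga^jq,q')$ with $i,j\in\{0,1\}$.
\end{proof}

\section{Preliminary results}

We pass from $\C$ to $\Qb$ by the Nullstellensatz: given a finitely generated $\Q$-subalgebra of $\C$ and finitely many of its nonzero elements, there is a homomorphism from it to $\Qb$ that kills none of them.

Let $K$ be a number field. For a place $v$ of $K$, let $|\cdot|_v$ extend the usual or the $p$-adic absolute value on $\Q$. Give $v$ the mass $[K_v:\Q_v]/[K:\Q]$, and write $\int$ for the corresponding weighted sum over places. The Archimedean places have total mass $1$, and $\int_\infty$ is the sum over these. For each of them we fix an embedding $K\subset\C$ inducing it. For $y\in K^*$, the product formula and the definition of the height read
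$$\int\log|y|_v=0,\qquad h(y)=\int\log^+|y|_v=\frac12\int\big|\log|y|_v\big|.$$
Recall that $h(1/y)=h(y)$, $h(yy')\leq h(y)+h(y')$ and $h(y+y')\leq h(y)+h(y')+\log2$.

For $y\in\C$, put $\hat y=y/\max(1,|y|^2)$. This is a positive multiple of $y$ in the closed unit disc.

\begin{lemma}\label{disc} Let $B\subset\C$ have $F\geq2$ elements. Then, with averages taken over $B$,
$$\E_{y\neq y'}\log|y-y'|\leq2\,\E\log^+|y|-|\E\hat y|^2+\frac{1+\log F}{F-1}.$$
\end{lemma}

\begin{proof} In the closed unit disc one has $|a-b|\leq|1-a\bar b|$. Considering the positions of $y,y'$ relative to the disc, we get
$$\log|y-y'|\leq\log^+|y|+\log^+|y'|+\log|1-\hat y\overline{\hat y'}|.$$
Put $\rho=1-1/F$. For $|\zeta|\leq1$ we have $|1-\zeta|\leq\rho^{-1}|1-\rho\zeta|$, and $\log\rho^{-1}\leq1/(F-1)$. Summing over all pairs, including the diagonal,
$$\sum_{y,y'}\log|1-\rho\hat y\overline{\hat y'}|=-\sum_{j\geq1}\frac{\rho^j}j\Big|\sum_y\hat y^j\Big|^2\leq-F(F-1)|\E\hat y|^2.$$
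Each of the $F$ diagonal terms is at least $-\log F$. Remove them and divide by $F(F-1)$.
\end{proof}

On $K^n$ we use the Euclidean norm at Archimedean places and the maximum norm at the others. Matrices carry the operator norms. For a finite set $S\subset GL_n(K)$, put $h(S)=\int\log^+\max_{g\in S}\|g\|_v$. The sequence $h(S^j)$ is subadditive, so the normalised height $\lim h(S^j)/j$ equals $\inf h(S^j)/j$. Breuillard's height gap theorem \cite{B1} can therefore be stated as follows.

\begin{theorem}\label{gap} There is $\eps_0=\eps_0(n)>0$ such that, if a finite set $S\subset GL_n(\Qb)$ generates a group which is not virtually solvable, then $h(S^j)\geq\eps_0j$ for all $j\geq1$.
\end{theorem}

We also need two elementary lemmas.

\begin{lemma}\label{span} Let $A\ni1$ generate a Zariski dense subgroup of an algebraic group $G$. Let $e$ be a vector in a $D$-dimensional representation of $G$. Then $A^De$ and $Ge$ have the same linear span.
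\end{lemma}

\begin{proof} The spans of $A^je$ increase with $j$, so two consecutive ones coincide for some $j\leq D$. That subspace is invariant under $A$, hence under $\langle A\rangle$, hence under $G$.
\end{proof}

Say that a finite subset $B$ of a group is {\em $m$-expanding} if $|BU|\geq m|U|$ for every finite subset $U$ of the group. Splitting $U$ among right cosets shows that it suffices to check this in any subgroup containing $B$. Clearly $B^j$ is then $m^j$-expanding.

\begin{lemma}\label{lift} If $\theta$ is a homomorphism and $\theta(B)$ is $m$-expanding, then so is $B$.\end{lemma}

\begin{proof} Let $U_t$ be the set of points with at least $t$ preimages in $U$. Every point of $\theta(B)U_t$ has at least $t$ preimages in $BU$. Hence $|BU|\geq\sum_{t\geq1}|\theta(B)U_t|\geq m\sum_{t\geq1}|U_t|=m|U|$.
\end{proof}

\section{Proof of Theorem \ref{sp}}

Let $L$ be an integer, large in terms of $\eps$, and let $M\geq L$ be large in terms of $L$ and $\eps$. We may assume that $|A|\geq k^M$. Remove $0$ from $A$. Specialisation does not increase $|kA^{(l)}|$, so we may assume that $A\subset K^*$ for a number field $K$.

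Let $H$ be the maximum of $h(a/b)$ over $a,b\in A$. Dividing $A$ by an element $b$ at which it is attained, we arrange that $1\in A$, that $h(y)\leq H$ for all $y\in A$, and that $h(x)=H$ for some $x\in A$. Set
$$\eta=\max\Big(H,\frac1{Lk}\Big),\qquad F=(10Lk)^2,\qquad z=\begin{cases}x^L&\mbox{if }H>1/(Lk),\\ 1&\mbox{otherwise.}\end{cases}$$
Then $(1+\log F')/(F'-1)\leq\eta$ for all $F'\geq F$. We may assume that $|A|\geq4F/\eps$. Since $1\in A$, all the sums
\begin{equation}\label{sums}y_0+y_1z+\dots+y_{k-1}z^{k-1},\qquad y_j\in A,\end{equation}
lie in $kA^{(Lk)}$.

The following lemma says that the leading digit can usually be recovered, up to a short list.

\begin{lemma}\label{key} There are sets $\mathcal L(S)\subset A$, for $S\in K$, each with fewer than $F$ elements, having the following property. If $0\leq n<k$ and $y_0,\dots,y_n$ are independent and uniform on $A$, then
$$y_0\in\mathcal L(y_0+y_1z+\dots+y_nz^n)$$
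with probability at least $1-\eps/2$.
\end{lemma}

Let us first deduce the theorem. For a string $(y_0,\dots,y_{k-1})$ put $S_i=\sum_{j\geq i}y_jz^{j-i}$, and call the position $i$ bad if $y_i\notin\mathcal L(S_i)$. By Markov's inequality, at least half of all strings have at most $\eps k$ bad positions. Fix the sum $S_0$ and the set of bad positions of such a string. As $S_{i+1}=(S_i-y_i)/z$, we can choose the digits in turn, with fewer than $F$ options at a good position and $|A|$ options at a bad one. So each sum comes from at most $2^kF^k|A|^{\eps k}$ of these strings, and the number of distinct sums \eqref{sums} is at least
$$|A|^{(1-\eps)k}/(4F)^k.$$
For $M$ large this gives \eqref{speq}, allowing for the removal of $0$.

\begin{proof}[Proof of Lemma \ref{key}]
Write $S=y_0+\tau$, where $\tau=\sum_{j=1}^ny_jz^j$, and put $\ell_v=\log^+|1/z|_v$. Let $\Omega_1$ consist of the finite places with $\ell_v>0$ and the Archimedean places with $\ell_v\geq12$. Let $\Omega_2$ consist of the Archimedean places with $0<\ell_v<12$. If $z=x^L$, then $\int\ell_v=L\eta$, so one of $\Omega_1,\Omega_2$ carries at least half of this integral. We shall use repeatedly that
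\begin{equation}\label{tail}\sum_{j\geq1}\mathbb P(X>jt)\leq\E X/t\end{equation}
for a nonnegative random variable $X$ and $t>0$.

\medskip
{\em Case 1: $W:=\int_{\Omega_1}\ell_v\geq L\eta/2$.} By the weight of a subset of $\Omega_1$ we mean the integral of $\ell_v$ over it. Put $\kappa_v=2$ at Archimedean places and $\kappa_v=1$ elsewhere. Let $\mathcal L(S)$ be the set of $y\in A$ such that
\begin{equation}\label{close}|S-y|_v\leq\kappa_ve^{-\ell_v/2}\end{equation}
on a subset of $\Omega_1$ of weight at least $3W/4$.

The inequality \eqref{close} holds for $y=y_0$ at any $v\in\Omega_1$ where $\log|y_j|_v\leq j\ell_v/2$ for all $j\geq1$. By \eqref{tail}, this condition fails with probability at most $2\,\E\log^+|y|_v/\ell_v$. The expected weight of the places where it fails is therefore at most $2H\leq4W/L$. So $y_0\in\mathcal L(S)$ with probability at least $1-16/L$.

It remains to bound $|\mathcal L(S)|$. Two distinct elements $y,y'$ of $\mathcal L(S)$ both satisfy \eqref{close} on a set of weight at least $W/2$, and there $|y-y'|_v\leq\kappa_v^2e^{-\ell_v/2}$. At every place we have $|y-y'|_v\leq\kappa_v\max(1,|y|_v)\max(1,|y'|_v)$. The Archimedean part of $\Omega_1$ has mass at most $W/12$. Hence
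$$\int_{\Omega_1}\log|y-y'|_v\leq\int_{\Omega_1}(\log^+|y|_v+\log^+|y'|_v)-\frac W4+\frac{W\log4}{12},$$
and the last two terms add up to at most $-W/8$. Suppose that $|\mathcal L(S)|\geq F$. Average over the pairs $y\neq y'$, using Lemma \ref{disc} at the Archimedean places outside $\Omega_1$ and the ultrametric inequality at the finite ones. The product formula gives $0\leq2H+\eta-W/8$. This is false for $L>48$.

\medskip
{\em Case 2: $\int_{\Omega_2}\ell_v\geq L\eta/2$, or $H\leq1/(Lk)$.} Now we work only at Archimedean places, and drop the subscript $v$. In the first alternative put $w=\ell/12$ on $\Omega_2$ and $w=0$ elsewhere. In the second put $w=1/k$ at all Archimedean places. Either way,
$$0\leq w\leq1,\qquad W:=\int_\infty w\geq\frac{L\eta}{24},\qquad|z|^j\leq e^{1-jw}\ \mbox{ for }j\leq k\mbox{ wherever }w>0.$$
Weight now refers to the integral of $w$.

Lemma \ref{disc} and the product formula show that
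\begin{equation}\label{sieve}\int_\infty|\E_{y\in B}\,\hat y|^2\leq2H+\eta\leq3\eta\qquad\mbox{whenever }B\subset A,\ |B|\geq F.\end{equation}
For complex functions $f,\psi$ on the Archimedean places, put $\langle f,\psi\rangle=\re\int_\infty\bar f\psi$, with the associated norm $\|\cdot\|_2$. By \eqref{sieve} and the Cauchy--Schwarz inequality, for every $\psi$
\begin{equation}\label{list}\big|\{y\in A:\ \langle\hat y,\psi\rangle>\sqrt{3\eta}\,\|\psi\|_2\}\big|<F.\end{equation}

Let $r\geq6$ be a parameter, and let $\Pi$ be the nearest-point projection of $\C$ onto the disc of radius $r$ about $0$. Put $\psi_S=\sqrt w\,\Pi(\sqrt w\,S)$, so that $\|\psi_S\|_2\leq r\sqrt W$ for every $S$. Define
$$\mathcal L(S)=\{y\in A:\ \langle\hat y,\psi_S\rangle>r\sqrt{3\eta W}\}.$$
By \eqref{list} this set has fewer than $F$ elements. Since $\tau$ is independent of $y_0$, applying \eqref{list} to $-\psi_\tau$ shows that
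\begin{equation}\label{noise}\langle\hat y_0,\psi_\tau\rangle\geq-r\sqrt{3\eta W}\end{equation}
with probability at least $1-F/|A|\geq1-\eps/4$.

The projection onto a convex set is monotone, and $\hat y_0$ is a positive multiple of $y_0=S-\tau$. So $\re\overline{\hat y_0}(\psi_S-\psi_\tau)\geq0$ at every place. Call a place {\em clean} if
$$1/2\leq|y_0|\leq2\qquad\mbox{and}\qquad\sqrt w\,|\tau|\leq r-2.$$
At a clean place $\psi_S-\psi_\tau=wy_0$, so that $\re\overline{\hat y_0}(\psi_S-\psi_\tau)\geq w/4$. If the clean places have weight at least $W/2$ and \eqref{noise} holds, then
$$\langle\hat y_0,\psi_S\rangle\geq W/8-r\sqrt{3\eta W}.$$
As $W\geq L\eta/24$, this puts $y_0$ in $\mathcal L(S)$ once $L$ is large in terms of $r$.

We now bound the expected weight of the places that are not clean. The first condition contributes $O(H)$, since $\int|\log|y||\leq2H$. For the second, write $\tau=\tau_1+\tau_2$ with $\tau_1=\sum z^j\hat y_j$. By independence,
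$$\E|\tau_1|^2\leq\sum|z|^{2j}+|\E\hat y|^2\Big(\sum|z|^j\Big)^2\ll\frac1w+\frac{|\E\hat y|^2}{w^2}.$$
By Chebyshev's inequality and \eqref{sieve} with $B=A$, the places where $\sqrt w\,|\tau_1|>r-3$ have expected weight $O((W+\eta)/r^2)$.

Next let $X_j=\log^+|y_j|$, so that $|y_j-\hat y_j|\leq2X_je^{X_j}$. By \eqref{tail}, outside an event of probability $2\,\E\log^+|y|/w$ we have $X_j\leq jw/2$ for all $j\geq1$, and then
$$|\tau_2|\leq2e\sum_{j\geq1}e^{-jw/2}X_j.$$
The right-hand side has expectation $O(\E\log^+|y|/w)$. So $|\tau_2|>1$ with probability $O(\E\log^+|y|/w)$, and the places where this happens have expected weight $O(H)$.

Altogether, the places that are not clean have expected weight $O((r^{-2}+L^{-1})W)$, with an absolute constant. Choose $r$ large in terms of $\eps$, and then $L$. By Markov's inequality, the clean places have weight at least $W/2$ with probability at least $1-\eps/4$. This proves the lemma.
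\end{proof}

\section{Proof of Theorem \ref{gr}}

The main case is that of a simple group.

\begin{proposition}\label{simple} Let $G$ be a connected simple algebraic group of adjoint type over $\C$. There is $N=N(G)$ such that, if a finite set $A\ni1$ generates a Zariski dense subgroup of $G$, then $A^N$ is $|A|$-expanding.
\end{proposition}

Before proving the proposition, let us derive the theorem from it. Here constants depend only on $d$. Suppose first that $1\in A$. Let $\mathbf G$ be the Zariski closure of $\langle A\rangle$, and let $\mathfrak s$ be the Lie algebra of the quotient of $\mathbf G^0$ by its solvable radical. Conjugation defines a homomorphism $\theta:\mathbf G\to{\rm Aut}(\mathfrak s)$. The identity component of $\ker\theta$ is the radical, so $R=\langle A\rangle\cap\ker\theta$ is virtually solvable, and $m=|\theta(A)|$. We may assume that $\mathfrak s\neq0$.

The group $G_0=\theta(\mathbf G^0)$ of inner automorphisms is a product of at most $d^2$ adjoint simple groups of bounded dimension. It is normal and of bounded index in ${\rm Aut}(\mathfrak s)$. Hence each coset of $G_0$ in $\theta(\mathbf G)$ contains a word of bounded length in $\theta(A)$. It follows that $B=\theta(A)^C\cap G_0$ has $\gg m$ elements, for a suitable $C$. Moreover, $B$ generates the dense subgroup $\langle\theta(A)\rangle\cap G_0$ of $G_0$. Indeed, a Schreier generator $t_1at_2^{-1}$ equals $(t_1at_3)(t_2t_3)^{-1}$, where $t_3$ is a short word in the coset of $t_2^{-1}$.

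Let $B_1$ be the largest of the projections of $B$ to the simple factors. Then $|B_1|\geq2$ and $|B_1|^{d^2}\gg m$, so $|B_1|^{O(1)}\geq m$. By Proposition \ref{simple} and Lemma \ref{lift}, a bounded power of $A$ is $m$-expanding. This is \eqref{exp}.

For an arbitrary $A$, apply \eqref{exp} to $A\cup\{1\}$. Since $|A^j|$ is nondecreasing and submultiplicative, for all $j,k\geq1$
$$m^{\lfloor jk/N\rfloor}\leq|(A\cup\{1\})^{jk}|\leq(jk+1)|A^k|^j.$$
Taking $j$-th roots and letting $j\to\infty$ gives \eqref{greq}.

\begin{proof}[Proof of Proposition \ref{simple}]
Constants now depend only on $G$. Realise $G$ in $GL_r$ by its adjoint representation, defined over $\Q$. This representation is irreducible, so $G$ spans the matrix algebra $M_r$ by Burnside's theorem. Put $n=r^2$.

\medskip
{\em Step 1: passing to a number field.} By Jordan's theorem there is $J=O(1)$ such that the $J$-th powers in any finite subgroup of $GL_r(\C)$ commute. The $J$-th powers are Zariski dense in $G$, so they span $M_r$. Also, $x^J$ is a linear function of $x^{\otimes J}$. By Lemma \ref{span}, applied to left multiplication on $M_r^{\otimes J}$, there are $x_1,\dots,x_n\in A^{O(1)}$ such that the matrices $w_i=x_i^J$ form a basis of $M_r$. Equivalently, the matrix $T=(\tr w_iw_j)$ is invertible.

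Any subgroup of $G$ containing $x_1,\dots,x_n$ is Zariski dense. Indeed, it is infinite, because the $w_i$ do not all commute. The Lie algebra of its closure is therefore nonzero, and it is invariant under all the $w_i$.

Specialise the entries of $A$ to $\Qb$, keeping the elements of $A$ distinct and $\det T\neq0$. The image still generates a dense subgroup of $G$. By Lemma \ref{lift} we may thus assume that $A\subset G(K)$ for a number field $K$, which we enlarge when necessary.

\medskip
{\em Step 2: an element whose height dominates $A$.} Let $\rho(g)\in SL_n(K)$ be the matrix of left multiplication by $g$ in the basis $w_1,\dots,w_n$. It has the same eigenvalues as $g$, and
\begin{equation}\label{reg}\rho(g)=T^{-1}\,(\tr w_igw_j)_{i,j}.\end{equation}
Choose $t=O(1)$ with all $w_i\in A^t$. Let $p\geq1$ be an integer, and let $E$ be the largest height of an eigenvalue of an element of $A^{p+2t}$.

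Let $A_0\subset A$ be the set of letters occurring in $x_1,\dots,x_n$. It has bounded size and generates a dense subgroup, which is not virtually solvable. The logarithm $\log^+|\tr u|_v$ is at most the sum of $\log^+|\mu|_v$ over the eigenvalues $\mu$ of $u$, plus $\log r$ if $v$ is Archimedean. Hence Theorem \ref{gap} and \eqref{reg} give
$$\eps_0p\leq h(\rho(A_0)^p)\leq C+C|A_0|^pE,$$
where $C$ does not depend on $p$. Fix $p=O(1)$ with $\eps_0p\geq2C$. Then $E\gg1$.

Call a number, vector or matrix {\em tame} if its entries have height $O(E)$. As $E\gg1$, tameness is preserved by boundedly many field operations, and so by linear algebra in bounded dimension. A tame matrix $X$ satisfies $\int\log^+\|X\|_v\ll E$. By \eqref{reg}, $\rho(a)$ is tame for every $a\in A$. Fix $g\in A^{p+2t}$ with an eigenvalue of height $E$.

\medskip
{\em Step 3: a representation in which $g$ contracts.} Let $\la_1,\dots,\la_n$ be the eigenvalues of $\rho(g)$. They are tame, and their product is $1$. For a proper nonempty set $I$ of indices, put
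$$\gamma_v=\Big(\min_{i\in I}\log|\la_i|_v-\max_{j\notin I}\log|\la_j|_v\Big)_+.$$
At each place, some $I$ gives $\gamma_v\geq n^{-1}\log\max_i|\la_i|_v$. So we can fix $I$ with $\int\gamma_v\gg E$. Let $\Omega$ be the set of places where $\gamma_v>0$, and put $\la=\prod_{i\in I}\la_i$.

At $v\in\Omega$ we have $|\la|_v>1$, and the remaining eigenvalues of $\bigwedge^{|I|}\rho(g)$ have absolute value at most $e^{-\gamma_v}|\la|_v$. In particular $\la$ is a simple eigenvalue. Let $\xi_0$ be a tame eigenvector for it. By complete reducibility, $\xi_0$ lies in an irreducible subrepresentation $(\sigma,V)$, of dimension $D=O(1)$. We have $D\geq2$, since $G$ has no nontrivial characters and $\la\neq1$. By Lemma \ref{span}, $V$ has a basis in $A^D\xi_0$. We use it to identify $V$ with $K^D$. Then $\xi_0$ and all the matrices $\sigma(a)$, $a\in A$, are tame.

Let $\phi$ be the left eigenvector of $\sigma(g)$ for $\la$ with $\phi(\xi_0)=1$, and put $Y=\la^{-1}\sigma(g)-\xi_0\otimes\phi$. Both are tame, and for every $M\geq1$
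\begin{equation}\label{power}\la^{-M}\sigma(g)^M=\xi_0\otimes\phi+Y^M.\end{equation}
At $v\in\Omega$, an isometric change of basis makes $Y$ upper triangular, with diagonal entries of absolute value at most $e^{-\gamma_v}$. Split $Y$ into its diagonal and nilpotent parts, and expand $Y^M$. A term with $D$ or more nilpotent factors vanishes. Hence for $M>D$
\begin{equation}\label{decay}\log\|Y^M\|_v\leq-(M-D)\gamma_v+D\log^+\|Y\|_v+D\log(2M)\,1_{v|\infty}.\end{equation}

\medskip
{\em Step 4: the digits.} Let $[\xi_0]$ be the line spanned by $\xi_0$. Its $G$-orbit is infinite, since $G$ is connected and $V$ is irreducible. So the sets $A^j[\xi_0]$ increase strictly with $j$.

Let $\mathcal B_j$ be the space of endomorphisms of $V$ that preserve every line in $A^j[\xi_0]$. These spaces decrease, and $\mathcal B_{j+1}=\bigcap_{a\in A}\sigma(a)\mathcal B_j\sigma(a)^{-1}$. So they are constant from $j=D^2$ on. The monoid generated by $A$ is Zariski dense in $G$, so an element of $\mathcal B_{D^2}$ preserves every line in $G[\xi_0]$. This orbit is irreducible and spans $V$, so the element is a scalar.

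We can therefore select at most $D^2$ lines in $A^{D^2}[\xi_0]$ which are simultaneously preserved only by scalars. As $G$ is simple of adjoint type, only its identity acts on $V$ as a scalar. Thus an element of $A$ is determined by the images of the selected lines, and $|A^{D^2+1}[\xi_0]|\geq|A|^{1/D^2}$.

Consequently there is a set $\mathcal D\subset A^{O(1)}$ such that the lines $\sigma(a)[\xi_0]$, $a\in\mathcal D$, are distinct, and
\begin{equation}\label{digits}|\mathcal D|\geq\max\big(4D^4,\,|A|^{1/D^2}\big).\end{equation}

\medskip
{\em Step 5: reading off the leading digit.} The dual of $V$ is irreducible, so by the argument of Lemma \ref{span} there are $s_1,\dots,s_D\in A^D$ such that the functionals $\phi\circ\sigma(s_i)$ form a basis. The inverse of the matrix they form is tame. Hence there is a function $b_v\geq0$ with $\int b_v\ll E$ such that
\begin{equation}\label{conn}\|\xi\|_v\leq e^{b_v}\max_i|\phi(\sigma(s_i)\xi)|_v\qquad\mbox{for all }\xi\in V\mbox{ and all }v.\end{equation}
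It is essential that this holds for every $\xi$, whatever its height.

Let $\nu$ be the probability measure on $\Omega$ with density proportional to $\gamma_v$. For $u\in\langle A\rangle$, put $\xi_u=\sigma(u)\xi_0$. Choose $s(u)\in\{s_1,\dots,s_D\}$ that attains the maximum in \eqref{conn}, for $\xi=\xi_u$, on a set $\Omega(u)\subset\Omega$ with $\nu(\Omega(u))\geq1/D$. Consider the map
$$\Phi(a,u)=a\,g^M\,s(u)\,u,\qquad a\in\mathcal D,\ u\in\langle A\rangle.$$
We claim that, for a suitable $M=O(1)$, it is at most $2D^2$-to-one.

By \eqref{power}, the vector $\sigma(\Phi(a,u))\xi_0$ is a nonzero multiple of
$$\sigma(a)\xi_0+\zeta,\qquad\mbox{where }\ \zeta=\frac{\sigma(a)Y^M\sigma(s(u))\xi_u}{\phi(\sigma(s(u))\xi_u)}.$$
By \eqref{decay} and \eqref{conn}, on $\Omega(u)$ we have $\log\|\zeta\|_v\leq-(M-D)\gamma_v+b'_v$. Here $b'_v\geq0$ depends on $a$ and $M$, and $\int b'_v\ll E+\log M$ with a constant independent of $a$ and $M$.

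Suppose that $\Phi(a,u)=\Phi(a',u')$ with $a\neq a'$. Then $\sigma(a)\xi_0+\zeta$ is parallel to the corresponding vector $\sigma(a')\xi_0+\zeta'$, so
$$\sigma(a)\xi_0\wedge\sigma(a')\xi_0=-\zeta\wedge\sigma(a')\xi_0-\sigma(a)\xi_0\wedge\zeta'-\zeta\wedge\zeta'.$$
The left-hand side is tame, and it is nonzero by the choice of $\mathcal D$. Let $\delta$ be one of its nonzero coordinates. Estimate $\delta$ by the right-hand side on $\Omega(u)\cap\Omega(u')$, and by tameness elsewhere. This gives
$$0=\int\log|\delta|_v\leq-(M-D)\int_{\Omega(u)\cap\Omega(u')}\gamma_v+O(E+\log M).$$
Since $\int\gamma_v\gg E\gg1$, we can fix $M=O(1)$ so large that this forces
$$\nu(\Omega(u)\cap\Omega(u'))\leq\frac1{4D^2}.$$

If a fibre of $\Phi$ involved $2D$ distinct digits, the union of the corresponding sets $\Omega(u)$ would have measure at least $2-\binom{2D}2/(4D^2)>1$, which is impossible. So each fibre involves fewer than $2D$ digits. Given the digit and the value of $\Phi$, the product $s(u)u$ is determined, which leaves at most $D$ options for $u$. This proves the claim.

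All the words $a\,g^Ms_i$ lie in $A^{N_0}$ for some $N_0=O(1)$. By the claim and \eqref{digits}, every finite $U\subset\langle A\rangle$ satisfies
$$|A^{N_0}U|\geq\frac{|\mathcal D||U|}{2D^2}\geq|\mathcal D|^{1/2}|U|\geq|A|^{1/(2D^2)}|U|.$$
Applying this $2D^2$ times completes the proof.
\end{proof}

\section*{Appendix}
We give examples showing which features of the two theorems cannot be improved.

\subsection*{Examples for Theorem \ref{sp}}
If $A=\{1,\dots,n\}$, then $|kA^{(l)}|\leq kn^l$. If $A=\{2,4,\dots,2^n\}$, then $|kA^{(l)}|\leq(ln)^k$. So the exponent $m$ requires at least $m$ factors and at least $m$ summands.

If $A$ is the group of $n$-th roots of unity, then $|kA^{(l)}|\leq\binom{n+k-1}k$ for every $l$. For $n\leq\sqrt k$ this is subexponential in $k$. So some power of $k$ has to appear in the denominator in \eqref{speq}.

\subsection*{Examples for Theorem \ref{gr}}
Let $B\subset SL_2(\C)$ be a pair of free generators, and let $A=\{2^jb:\ 0\leq j<n,\ b\in B\}$. Then $|A|=2n$, while $|A^k|\leq kn2^k$. So the number of cosets $m$ cannot be replaced by $|A|$ in general.

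Next, let $U\subset SL_2(\C)$ be a large finite group of diagonal matrices, and let $A=U\cup\{b\}$ with $b$ generic. Then $\langle A\rangle$ is Zariski dense, but $|AU|=2|U|$. So $A$ has to be raised to a power in \eqref{exp}.

\end{document}
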